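\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}

\newcommand{\KM}{\mathrm{K}^{\mathrm{M}}}
\newcommand{\KQ}{\mathrm{K}}
\newcommand{\GQ}{\mathrm{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{The Kato--Kuzumaki conjecture at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

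\begin{abstract}
We prove the $p$-primary part of the conjecture of Kato and Kuzumaki for every function field over a perfect field of characteristic $p$. Together with a theorem of Izquierdo, this gives the whole conjecture for global function fields. The main step holds over any field $K$ with $[K:K^p]=p^m$: the Euler characteristic of a coherent sheaf on a proper $K$-scheme $X$ annihilates the $p$-primary part of $\KM_m(K)$ modulo norms from the closed points of $X$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{section: introduction}

Kato and Kuzumaki \cite{KK} proposed a description of the dimension of a field in terms of hypersurfaces of low degree and Milnor $K$-theory. We prove the $p$-primary part of their conjecture for function fields of any transcendence degree over a perfect field of characteristic $p$. For global function fields, this was the missing part.

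\subsection{The conjecture of Kato and Kuzumaki}
Let $K$ be a field, let $X$ be a nonempty $K$-scheme of finite type and let $q \geq 0$. We write $N_q(X/K)$ for the subgroup of the Milnor $K$-group $\KM_q(K)$ generated by the norms from all finite extensions $L/K$ with $X(L) \neq \emptyset$, and we set
\[
Q_q(X/K) := \KM_q(K)/N_q(X/K).
\]
This group is killed by the degree of any closed point of $X$. Hence it is the direct sum of its primary components $Q_q(X/K)\{\ell\}$, and $Q_q(X/K)\{\ell\}=0$ if and only if $Q_q(X/K)/\ell=0$.

\begin{definition} \label{definition: Ciq}
Let $i,q \geq 0$. The field $K$ has \emph{property $C_i^q$} if $Q_q(X/L)=0$ for every finite extension $L/K$ and every hypersurface $X \subset \PP^n_L$ of degree $d \geq 1$ with $d^i \leq n$. Given a prime $\ell$, it has \emph{property $C_i^q$ at $\ell$} if $Q_q(X/L)\{\ell\}=0$ for all such $L$ and $X$.
\end{definition}

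The conjecture states that $K$ has property $C_i^q$ if and only if $\dim K \leq i+q$. Here $\dim K$ is the cohomological dimension, with the contribution of the characteristic replaced by Kato's $p$-dimension. The conjecture is false for certain very large fields, by Merkurjev \cite{Mer} and by Colliot-Th\'el\`ene and Madore \cite{CTM}. The problem is to decide it for the fields of arithmetic and geometry.

Kato and Kuzumaki obtained results on $C_1^1$ for hypersurfaces of prime degree. Wittenberg \cite{Wit} proved that $p$-adic fields and totally imaginary number fields have property $C_1^1$. Building on \cite{ELW}, he introduced the \emph{strong $C_1^q$ property}, which asks that $\chi(X,\cE)$ annihilate $Q_q(X/K)$ for every coherent sheaf $\cE$ on a proper $K$-scheme $X$. Izquierdo \cite{Izq} proved the conjecture for function fields of complex varieties.

\subsection{The setting of positive characteristic}
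A global function field, that is, the function field of a curve over a finite field, has dimension $2$. Properties $C_2^0$ and $C_0^2$ are known for it, so the conjecture comes down to $C_1^1$. In characteristic $p$, Wittenberg's method obtains regular models from Gabber's alterations of degree prime to $\ell$, which requires $\ell \neq p$. Combining it with a local-global principle, Izquierdo obtained the following.

\begin{theorem}[Izquierdo {\cite[Theorem B]{Izq}}] \label{theorem: izquierdo}
Let $K$ be a global function field of characteristic $p$, and let $X \subset \PP^n_K$ be a hypersurface of degree $d \leq n$. Then the exponent of $Q_1(X/K)$ is a power of $p$.
\end{theorem}

To our knowledge, the vanishing of this $p$-group has remained open.

\subsection{Main theorems}
Let $k$ be a perfect field of characteristic $p$, and let $K/k$ be a finitely generated extension of transcendence degree $m$. We call $K$ a \emph{function field over $k$}, and we set
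\[
\delta(K) := \begin{cases}
m+1 & \text{if $k$ has a finite extension of degree divisible by $p$;}\\
m & \text{otherwise.}
\end{cases}
\]
This is Kato's $p$-dimension of $K$; only the displayed formula will be used.

\begin{theorem}[Theorem \ref{theorem: main}] \label{theorem: main intro}
Let $K$ be a function field over a perfect field of characteristic $p$. Then $K$ has property $C_i^q$ at $p$ if and only if $i+q \geq \delta(K)$.
\end{theorem}

In particular, this applies to every finitely generated field of characteristic $p$. Together with Theorem \ref{theorem: izquierdo}, it yields:

\begin{corollary}[Corollary \ref{corollary: global}] \label{corollary: global intro}
The conjecture of Kato and Kuzumaki holds for every global function field $K$. In particular, if $X \subset \PP^n_K$ is a hypersurface of degree $d \leq n$, then every element of $K^{\times}$ is a product of norms from finite extensions over which $X$ has a rational point.
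\end{corollary}

In transcendence degree at least two we treat only the prime $p$, and we make no claim about the other primes. Theorem \ref{theorem: main intro} rests on the strong $C_1^m$ property at $p$, which requires no arithmetic hypothesis on the field.

\begin{theorem}[Theorem \ref{theorem: euler}] \label{theorem: euler intro}
Let $K$ be any field of characteristic $p$ with $[K:K^p]=p^m<\infty$. Let $X$ be a nonempty proper $K$-scheme and let $\cE$ be a coherent sheaf on $X$. Then $\chi(X,\cE)$ annihilates $Q_m(X/K)\{p\}$.
\end{theorem}

It follows that every such field has property $C_1^m$ at $p$; see Corollary \ref{corollary: systems}.

\subsection{Proof-sketch of the main theorems}
In place of regular models we use the absolute Frobenius morphism $F$. Given $\alpha \in \KM_m(K)$, the class $\cE \otimes \alpha$ in the $K$-theory of coherent sheaves on $X$ pushes forward to $\chi(X,\cE)\alpha$. We filter this $K$-theory by the dimension of the support. With coefficients in $\ZZ/p^r$, the operator $F_*$ acts as multiplication by $p^j$ on the part coming from points of dimension $j$. Iterating $F_*$ therefore moves our class onto finitely many closed points. This does not change its image in $\KM_m(K)/p^r$, because $F_*$ is the identity on that group when $[K:K^p]=p^m$. Theorem \ref{theorem: euler intro} follows.

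Now let $K$ be a function field. A symbol of length $q$ which is nonzero modulo $p$ is defined over a subfield $K_1$ such that $[K_1:K_1^p]=p^q$ and $K/K_1$ is regular. The counting argument of Tsen and Lang \cite{Lang} replaces the given hypersurface over $K$ by a system of equations over $K_1$. We then apply Theorem \ref{theorem: euler intro} to the Koszul complex of this system.

Separating the steps of the support filtration by the eigenvalues of Frobenius or of Adams operations is a classical idea; see \cite{Sou}. For $m=0$, Theorem \ref{theorem: euler intro} is a bound on the index of a variety over a perfect field, and as far as we know this case goes back to Haution \cite{Hau}. The use of Euler characteristics for property $C_1^q$ is due to Wittenberg \cite{Wit}. The passage to a subfield containing the entries of a symbol was used over the complex numbers by Izquierdo \cite{Izq}. The new point is that the Frobenius argument works over an imperfect field, provided that it is run in degree $m$ instead of degree $0$.

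\subsection{Outline of the paper}
In \S\ref{section: failure} we show that $C_i^q$ fails at $p$ when $i+q<\delta(K)$. In \S\ref{section: preliminaries} we recall the results on the $K$-theory of fields that we need, and we compute the Frobenius transfer. Theorem \ref{theorem: euler intro} is proved in \S\ref{section: norms}, and the reduction to a subfield is carried out in \S\ref{section: subfields}. We prove Theorem \ref{theorem: main intro} and Corollary \ref{corollary: global intro} in \S\ref{section: proof}.

\subsection{Notation and conventions}
We write $\KQ_n$ for Quillen $K$-theory and $\GQ_n(X)$ for the $K$-theory of coherent sheaves on a noetherian scheme $X$. Groups with coefficients in $\ZZ/p^r$ are the homotopy groups of the reduction modulo $p^r$ of the corresponding spectrum. If $X$ is of finite type over a field, $X_{(j)}$ is the set of points whose closure has dimension $j$.

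We use the following standard properties of the norm maps in Milnor $K$-theory; see \cite[Chapter 7]{GS}.
\begin{enumerate}
\item[\textbf{(N1)}] Norms are transitive and satisfy the projection formula.
\item[\textbf{(N2)}] Let $L/K$ be finite and let $K'/K$ be any extension. Then
\[
\res_{K'/K} \circ N_{L/K} = \sum_j e_j\, N_{L_j/K'} \circ \res_{L_j/L},
\]
where the $L_j$ are the residue fields of $L \otimes_K K'$ and the $e_j$ are the lengths of its local factors. In particular, restriction maps $N_q(X/K)$ into $N_q(X_{K'}/K')$.
\item[\textbf{(N3)}] Let $L/K$ be a finite extension of complete discretely valued fields, with residue extension $\lambda/\kappa$. Then the tame symbols satisfy $\partial \circ N_{L/K} = N_{\lambda/\kappa} \circ \partial$.
\end{enumerate}
Property $C_i^q$ implies $C_{i+1}^q$ by definition, and it implies $C_i^{q+1}$ by the projection formula. The same holds at each prime.

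\section{Failure below the dimension} \label{section: failure}

In this section we prove the easier implication of Theorem \ref{theorem: main intro}, using the usual anisotropic forms over iterated Laurent series fields.

\begin{proposition} \label{proposition: failure}
Let $K$ be a function field over a perfect field $k$ of characteristic $p$. If $i+q<\delta(K)$, then $K$ does not have property $C_i^q$ at $p$.
\end{proposition}

\begin{proof}
Let $m$ be the transcendence degree of $K/k$ and set $\delta := \delta(K)$. After increasing $i$, we may assume that $i+q=\delta-1$. Then $s := m-q \geq 0$.

We are free to replace $k$ by a finite extension and $K$ by a compositum. This does not change $\delta$: the absolute Galois group of $k$ is torsion-free by the theorem of Artin and Schreier, so its Sylow $p$-subgroups are trivial or infinite. Hence we may assume that $K$ has a smooth model over $k$ with a rational point and, if $\delta=m+1$, that $k$ has an extension $k'$ of degree $p$. A regular system of parameters $t_1,\ldots,t_m$ at the rational point gives an embedding
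\[
K \subseteq \widehat{K} := \kappa(\!(t_{s+1})\!)\cdots(\!(t_m)\!), \qquad \kappa := k(\!(t_1)\!)\cdots(\!(t_s)\!).
\]
Let $g$ be the norm form of $k'/k$ if $\delta=m+1$, and let $g(y)=y^p$ if $\delta=m$. In both cases $g$ has degree $p$ and has no nontrivial zero over a finite extension of $k$ of degree prime to $p$. Consider the form
\[
f := \sum_{\mu \in \{0,\ldots,p-1\}^s} t_1^{\mu_1}\cdots t_s^{\mu_s}\, g(y_{\mu}),
\]
where the $y_\mu$ are disjoint sets of variables. It has $p^{\delta-q}=p^{i+1}$ variables. Thus it defines a hypersurface $X \subset \PP^n_K$ of degree $p$, with $n=p^{i+1}-1 \geq p^i$.

We claim that $f$ has no nontrivial zero over a finite extension $\lambda/\kappa$ of degree prime to $p$. Let $v$ be the extension to $\lambda$ of the rank $s$ valuation of $\kappa$, and let $\Gamma$ be its value group. The index $[\Gamma:\ZZ^s]$ and the residue degree are prime to $p$. It follows that the vectors $\mu$ are distinct modulo $p\Gamma$, and that for every nonzero vector $y$ we have $g(y)\neq 0$ and $v(g(y)) \in p\Gamma$. The nonzero summands of $f$ therefore have distinct valuations, which proves the claim.

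Let $\partial \colon \KM_q(\widehat{K}) \to \KM_0(\kappa)=\ZZ$ be the composite of the $q$ tame symbols. Let $L/\widehat{K}$ be a finite extension over which $f$ has a nontrivial zero, and let $\lambda/\kappa$ be the residue extension for the rank $q$ valuation. The coefficients of $f$ lie in $\kappa$. After rescaling the zero and reducing it, we get a nontrivial zero over $\lambda$, so $p$ divides $[\lambda:\kappa]$. By \textbf{(N3)}, the image of $\partial \circ N_{L/\widehat{K}}$ is contained in $p\ZZ$.

By \textbf{(N2)}, $\partial$ thus induces a homomorphism $Q_q(X/K) \to \ZZ/p$. It is surjective, because $\partial\{t_{s+1},\ldots,t_m\}=\pm 1$.
\end{proof}

\section{Preliminaries on $K$-theory in characteristic $p$} \label{section: preliminaries}

We will use the following two theorems.

\begin{theorem}[Bloch--Kato--Gabber {\cite[Theorem 2.1]{BK}}] \label{theorem: BKG}
For every field $L$ of characteristic $p$, the map
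\[
\KM_q(L)/p \longrightarrow \Omega^q_L, \qquad \{a_1,\ldots,a_q\} \longmapsto \dlog a_1 \wedge \cdots \wedge \dlog a_q,
\]
is injective.
\end{theorem}

\begin{theorem}[Geisser--Levine {\cite[Theorem 8.1]{GL}}, with Izhboldin \cite{Izh}] \label{theorem: GL}
Let $L$ be a field of characteristic $p$. For all $n \geq 0$ and $r \geq 1$, the group $\KQ_n(L)$ has no $p$-torsion, and the natural map $\KM_n(L)/p^r \to \KQ_n(L;\ZZ/p^r)$ is an isomorphism.
\end{theorem}

The next compatibility is well known, and we recall its proof.

\begin{lemma} \label{lemma: transfers}
For a finite extension $L/K$, the natural maps $\KM_n \to \KQ_n$ carry the norm $N_{L/K}$ to the transfer $\KQ_n(L) \to \KQ_n(K)$.
\end{lemma}

\begin{proof}
By transitivity, we may assume that $L$ is the residue field of a closed point $x$ of the affine line over $K$. Let $\beta \in \KM_n(L)$. By Milnor's exact sequence, there is an element $\gamma \in \KM_{n+1}(K(t))$ whose tame symbol is $\beta$ at $x$ and is zero at the other closed points of the affine line. By definition, $N_{L/K}(\beta)=-\partial_{\infty}(\gamma)$. Consider the localization sequence
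\[
\KQ_{n+1}(K(t)) \longrightarrow \bigoplus_{y \in (\PP^1_K)_{(0)}} \KQ_n(\kappa(y)) \longrightarrow \GQ_n(\PP^1_K).
\]
On symbols, the first map is given by the tame symbols, up to a sign depending only on $n$; see \cite[Chapter V, \S 6]{Wei}. Pushing forward to $\Spec(K)$, we find that the transfer of $\beta$ is also equal to $-\partial_\infty(\gamma)$.
\end{proof}

If $[L:L^p]$ is finite, then the Frobenius morphism $F \colon \Spec(L) \to \Spec(L)$ is finite, and it induces a transfer $F_*$ on the $K$-theory of $L$.

\begin{lemma} \label{lemma: frobenius on fields}
Let $m,j \geq 0$, and let $L$ be a field of characteristic $p$ with $[L:L^p]=p^{m+j}$. Then $F_*$ acts on $\KQ_m(L;\ZZ/p^r)$ as multiplication by $p^j$.
\end{lemma}

\begin{proof}
Let $\sigma \in \KQ_m(L)$ be the image of a symbol $\{a_1,\ldots,a_m\}$. Then $F^*\sigma$ is the image of $\{a_1^p,\ldots,a_m^p\}$, so $F^*\sigma=p^m\sigma$. On the other hand, the functor $F_*F^*$ is the tensor product with the vector space $F_*L$, which has dimension $p^{m+j}$. Hence
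\[
p^m F_*\sigma = F_*F^*\sigma = p^{m+j}\sigma .
\]
Since $\KQ_m(L)$ has no $p$-torsion, we obtain $F_*\sigma=p^j\sigma$. By Theorem \ref{theorem: GL}, the images of symbols generate $\KQ_m(L;\ZZ/p^r)$.
\end{proof}

We conclude with a standard implication between the properties of Definition \ref{definition: Ciq}, valid in any characteristic.

\begin{lemma} \label{lemma: C1 implies C0}
Let $q \geq 1$, and suppose that $K$ has property $C_1^{q-1}$ at a prime $\ell$. Then, for all finite extensions $L'/L/K$, the norm $\KM_q(L')/\ell \to \KM_q(L)/\ell$ is surjective. In particular, $K$ has property $C_0^q$ at $\ell$.
\end{lemma}

\begin{proof}
We argue by induction on $d := [L':L]$, the case $d=1$ being clear. It suffices to treat an element $\{a\}\cdot\beta$ with $a \in L^\times$ and $\beta \in \KM_{q-1}(L)$. Let $X \subset \PP^d_L$ be the hypersurface $N_{L'/L}(y)=az^d$. By hypothesis, $\beta$ is congruent modulo $\ell$ to a sum of elements $N_{E/L}(\beta_E)$ with $X(E)\neq\emptyset$. By \textbf{(N1)}, it is enough to show that each $\{a\}\cdot\beta_E$ is, modulo $\ell$, a norm from a residue field $E'$ of $L'\otimes_L E$.

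If $L' \otimes_L E$ is not a field, then $[E':E]<d$ and the induction hypothesis applies. If it is a field, then its norm form is anisotropic over $E$, so any point of $X(E)$ has $z \neq 0$. In that case $a$ is a norm from $E'$, and we conclude by the projection formula.
\end{proof}

\section{Constructing norms from coherent sheaves} \label{section: norms}

Throughout this section, $K$ is a field of characteristic $p$ with $[K:K^p]=p^m<\infty$. The degree of a field over its subfield of $p$th powers is unchanged by finite extensions, and it is multiplied by $p$ when one adjoins an indeterminate. Thus, if $X$ is a $K$-scheme of finite type,
\begin{equation} \label{equation: p-degree}
[\kappa(x):\kappa(x)^p]=p^{m+j} \qquad \text{for all } x \in X_{(j)}.
\end{equation}
The absolute Frobenius $F \colon X \to X$ is a finite morphism of schemes, so it induces an endomorphism $F_*$ of $\GQ_m(X;\ZZ/p^r)$.

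\begin{proposition} \label{proposition: moving}
Let $X$ be a nonempty $K$-scheme of finite type, let $r \geq 1$ and set $e := r \dim X$. Then the image of $F_*^{\,e}$ on $\GQ_m(X;\ZZ/p^r)$ is contained in the image of the pushforward map
\[
\bigoplus_{x \in X_{(0)}} \KQ_m(\kappa(x);\ZZ/p^r) \longrightarrow \GQ_m(X;\ZZ/p^r).
\]
\end{proposition}

\begin{proof}
Let $\cM_j$ be the category of coherent sheaves on $X$ whose support has dimension at most $j$. The functor $F_*$ is exact. It preserves each $\cM_j$, because $F$ is the identity on the underlying space.

Taking stalks identifies $\cM_j/\cM_{j-1}$ with the direct sum, over $x \in X_{(j)}$, of the categories of $\cO_{X,x}$-modules of finite length. By localization and d\'evissage \cite[\S 5 and \S 7.5]{Qui}, we get exact sequences
\begin{equation} \label{equation: localization}
\KQ_m(\cM_{j-1};\ZZ/p^r) \longrightarrow \KQ_m(\cM_j;\ZZ/p^r) \longrightarrow \bigoplus_{x \in X_{(j)}} \KQ_m(\kappa(x);\ZZ/p^r),
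\end{equation}
and for $j=0$ the second map is an isomorphism.

On the stalk at $x$, the functor $F_*$ is restriction of scalars along the Frobenius of $\cO_{X,x}$. It preserves the subcategory of $\kappa(x)$-vector spaces, where it is restriction of scalars along the Frobenius of $\kappa(x)$. Hence \eqref{equation: localization} is compatible with $F_*$, and $F_*$ acts on each summand on the right by the Frobenius transfer of $\kappa(x)$. By \eqref{equation: p-degree} and Lemma \ref{lemma: frobenius on fields}, this action is multiplication by $p^j$.

The right-hand term of \eqref{equation: localization} is killed by $p^r$, by Theorem \ref{theorem: GL}. For $j \geq 1$ it is therefore killed by $F_*^{\,r}$. It follows that $F_*^{\,r}$ maps $\KQ_m(\cM_j;\ZZ/p^r)$ into the image of $\KQ_m(\cM_{j-1};\ZZ/p^r)$. We apply this for $j=\dim X,\ldots,1$ in turn.
\end{proof}

\begin{theorem} \label{theorem: euler}
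Let $X$ be a nonempty proper $K$-scheme and let $\cE$ be a coherent sheaf on $X$. Then $\chi(X,\cE)$ annihilates $Q_m(X/K)\{p\}$.
\end{theorem}

\begin{proof}
Choose $r \geq 1$ such that $p^r$ kills $Q_m(X/K)\{p\}$, so that this group is identified with $Q_m(X/K)/p^r$. Let $\pi \colon X \to \Spec(K)$ be the structure morphism. Recall that $\GQ$-theory is covariant for proper morphisms of noetherian schemes and satisfies the projection formula \cite[3.16--3.17]{TT}. For projective $X$, which is the only case needed later, see also \cite[\S 7.2]{Qui}.

Let $\alpha \in \KM_m(K)$. The exact functor $V \mapsto \cE \otimes_K V$ sends $\alpha$ to a class in $\GQ_m(X)$. Let $\xi$ be its image in $\GQ_m(X;\ZZ/p^r)$. By the projection formula,
\[
\pi_*\xi=\chi(X,\cE)\,\alpha \qquad \text{in } \KQ_m(K;\ZZ/p^r).
\]
We have $\pi \circ F = F \circ \pi$ as morphisms of schemes. Moreover, $F_*$ is the identity on $\KQ_m(K;\ZZ/p^r)$, by Lemma \ref{lemma: frobenius on fields} with $j=0$. Hence, for every $e \geq 0$,
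\[
\pi_*F_*^{\,e}\xi=F_*^{\,e}\pi_*\xi=\chi(X,\cE)\,\alpha.
\]
By Proposition \ref{proposition: moving}, the class $\chi(X,\cE)\alpha$ is therefore a finite sum of transfers of elements of $\KQ_m(\kappa(x);\ZZ/p^r)$, where the $x$ are closed points of $X$. By Theorem \ref{theorem: GL} and Lemma \ref{lemma: transfers}, this means that
\[
\chi(X,\cE)\,\alpha \in N_m(X/K)+p^r\,\KM_m(K). \qedhere
\]
\end{proof}

\begin{remark}
For $m=1$, which is the case of global function fields, Theorem \ref{theorem: GL} is not needed. If $[L:L^p]=p^{1+j}$, then $F_*$ acts on $\KQ_1(L)=L^\times$ by $a \mapsto a^{p^j}$. The sequences \eqref{equation: localization} with integral coefficients then show that $\prod_{j=1}^{\dim X}(p^j-F_*)$ moves every class of $\GQ_1(X)$ onto closed points. Consequently the whole group $Q_1(X/K)$ is killed by
\[
\chi(X,\cE)\prod_{j=1}^{\dim X}(p^j-1).
\]
\end{remark}

In the next statement the equations are not required to form a regular sequence, and some of them may be zero.

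\begin{corollary} \label{corollary: systems}
Let $Z \subseteq \PP^N_K$ be defined by forms of positive degrees $d_1,\ldots,d_c$ with $d_1+\cdots+d_c \leq N$. Then $Z$ is nonempty and $Q_m(Z/K)\{p\}=0$. In particular, $K$ has property $C_1^m$ at $p$.
\end{corollary}

\begin{proof}
The scheme $Z$ is nonempty because $c \leq N$. The homology sheaves $\cH_j$ of the Koszul complex of the given forms are coherent $\cO_Z$-modules. Writing $d_J := \sum_{u \in J}d_u$, we have
\[
\sum_j (-1)^j\chi(Z,\cH_j)=\sum_{J \subseteq \{1,\ldots,c\}}(-1)^{|J|}\chi(\PP^N_K,\cO(-d_J))=1,
\]
because $\chi(\PP^N_K,\cO(-b))=0$ for $1 \leq b \leq N$. Each $\chi(Z,\cH_j)$ kills $Q_m(Z/K)\{p\}$ by Theorem \ref{theorem: euler}, so this group is zero. The last assertion follows by taking $c=1$, since $[L:L^p]=p^m$ for every finite extension $L/K$.
\end{proof}

\section{Constructing equations over a subfield} \label{section: subfields}

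Theorem \ref{theorem: euler} concerns symbols whose length is the exponent $m$ in $[K:K^p]=p^m$. To treat shorter symbols, we pass to a smaller field. Recall that if $K/K_1$ is a regular extension, then $K \otimes_{K_1} L$ is a field for every finite extension $L/K_1$.

\begin{lemma} \label{lemma: subfield}
Let $K$ be a function field of transcendence degree $m$ over a perfect field $k$ of characteristic $p$. Let $\{a_1,\ldots,a_q\}$ be a symbol which is nonzero in $\KM_q(K)/p$, and let $K_1$ be the algebraic closure of $k(a_1,\ldots,a_q)$ in $K$. Then:
\begin{enumerate}
\item $K_1$ is a function field of transcendence degree $q$ over $k$, so that $[K_1:K_1^p]=p^q$;
\item $K/K_1$ is a regular extension of transcendence degree $m-q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{theorem: BKG}, the differentials $da_1,\ldots,da_q$ are linearly independent in $\Omega^1_K=\Omega^1_{K/k}$. Complete them to a basis $da_1,\ldots,da_m$. Since $k$ is perfect, $a_1,\ldots,a_m$ is a separating transcendence basis of $K/k$. This gives (1), because a subextension of a finitely generated extension is finitely generated.

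Moreover, $K$ is finite and separable over the purely transcendental extension $K_1(a_{q+1},\ldots,a_m)$ of $K_1$. Thus $K/K_1$ is separable. Since $K_1$ is algebraically closed in $K$, we get (2).
\end{proof}

The following is the construction of Tsen and Lang \cite{Lang}, in the form that we need.

\begin{proposition} \label{proposition: tsen-lang}
Let $K/K_1$ be a finitely generated regular extension of transcendence degree $s$. Let $X \subset \PP^n_K$ be a hypersurface of degree $d$, with $d^s \leq n$. Then there is a nonempty subscheme $Z \subseteq \PP^N_{K_1}$, defined by $c$ forms of degree $d$, such that:
\begin{enumerate}
\item for every $q$, restriction maps $N_q(Z/K_1)$ into $N_q(X/K)$;
\item if $d^{s+1} \leq n$, then $cd \leq N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f$ be an equation of $X$. Choose a finite-dimensional $K_1$-subspace $S \subseteq K$ which contains $1$ and the coefficients of $f$, and which generates $K$ as a field over $K_1$. Let $S^e$ be the span of the products of $e$ elements of $S$. The graded domain $\bigoplus_{e\geq 0} S^e$ is generated in degree one and has dimension $s+1$. Hence, for large $e$, the dimension of $S^e$ is a polynomial in $e$ of degree $s$.

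The form $f$ defines a homogeneous polynomial map $(S^e)^{n+1} \to S^{de+1}$ of degree $d$ over $K_1$. Set
\[
N+1 := (n+1)\dim S^e, \qquad c := \dim S^{de+1},
\]
and let $Z \subseteq \PP^N_{K_1}$ be the zero scheme of the $c$ coordinates of this map. As $e$ tends to infinity, $c/(N+1)$ tends to $d^s/(n+1)$. For large $e$ we therefore have $c \leq N$, so that $Z$ is nonempty. If $d^{s+1}\leq n$, we also have $cd \leq N$ for large $e$.

Let $L/K_1$ be a finite extension with $Z(L) \neq \emptyset$, and consider the field $L' := K \otimes_{K_1} L$. A point of $Z(L)$ gives a nonzero vector in $(S^e \otimes_{K_1} L)^{n+1} \subseteq (L')^{n+1}$ on which $f$ vanishes. Thus $X(L') \neq \emptyset$. By \textbf{(N2)} we have $\res_{K/K_1}\circ N_{L/K_1}=N_{L'/K}\circ\res_{L'/L}$, which proves (1).
\end{proof}

\section{The conjecture for function fields} \label{section: proof}

We can now prove the results announced in the introduction.

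\begin{theorem} \label{theorem: main}
Let $K$ be a function field over a perfect field $k$ of characteristic $p$. Then $K$ has property $C_i^q$ at $p$ if and only if $i+q \geq \delta(K)$.
\end{theorem}

\begin{proof}
The condition is necessary by Proposition \ref{proposition: failure}. Suppose that $i+q \geq \delta(K)$, and let $m$ be the transcendence degree of $K/k$. Every finite extension of $K$ is a function field over $k$ with the same value of $\delta$. Hence it suffices to consider a hypersurface $X \subset \PP^n_K$ of degree $d$ with $d^i \leq n$, and to prove that every symbol $\alpha=\{a_1,\ldots,a_q\}$ satisfies
\begin{equation} \label{equation: goal}
\alpha \in N_q(X/K)+p\,\KM_q(K).
\end{equation}
For $q=0$, the only symbol is $1 \in \ZZ$.

We may assume that $\alpha$ is nonzero modulo $p$. Let $K_1$ be the subfield given by Lemma \ref{lemma: subfield}, and set $s := m-q$. Since $s \leq i$, we have $d^s \leq n$, so Proposition \ref{proposition: tsen-lang} provides a nonempty scheme $Z \subseteq \PP^N_{K_1}$. The symbol $\alpha$ is the restriction of an element of $\KM_q(K_1)$. By part (1) of that proposition, \eqref{equation: goal} will follow from
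\begin{equation} \label{equation: reduced goal}
Q_q(Z/K_1)\{p\}=0.
\end{equation}

\smallskip
\noindent\textbf{The case when $\delta(K)=m+1$.} Here $s+1 \leq i$, so that $d^{s+1} \leq n$. By Proposition \ref{proposition: tsen-lang}(2), the degrees of the equations of $Z$ add up to at most $N$. Since $[K_1:K_1^p]=p^q$, Corollary \ref{corollary: systems} applied to $K_1$ gives \eqref{equation: reduced goal}.

\smallskip
\noindent\textbf{The case when $\delta(K)=m$.} This case is parallel to that of complex function fields in \cite{Izq}. We argue by induction on $q$, for all function fields over $k$ and all $i$ at once.

If $q=0$, then $K_1$ is finite over $k$. Every closed point of $Z$ then has degree prime to $p$, and \eqref{equation: reduced goal} holds.

Suppose that $q \geq 1$. Since $\delta(K_1)=q$, the induction hypothesis shows that $K_1$ has property $C_1^{q-1}$ at $p$. Let $L$ be the residue field of a closed point of $Z$. By Lemma \ref{lemma: C1 implies C0}, the norm $\KM_q(L)/p \to \KM_q(K_1)/p$ is surjective. This gives \eqref{equation: reduced goal}.
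\end{proof}

\begin{remark}
A hypersurface $X$ of degree $d$ has a zero-cycle of degree $d$, so $d$ kills $Q_q(X/K)$. If $d$ is a power of $p$, Theorem \ref{theorem: main} therefore gives the integral statement $N_q(X/K)=\KM_q(K)$ whenever $d^i \leq n$ and $i+q \geq \delta(K)$.
\end{remark}

\begin{corollary} \label{corollary: global}
A global function field has property $C_i^q$ if and only if $i+q \geq 2$.
\end{corollary}

\begin{proof}
Let $K$ be a global function field of characteristic $p$, so that $\delta(K)=2$. If $i+q \leq 1$, then $C_i^q$ fails by Proposition \ref{proposition: failure}. For the converse, it suffices to establish $C_2^0$, $C_1^1$ and $C_0^2$.

Property $C_2^0$ holds because global function fields are $C_2$ \cite{Lang}. Property $C_1^1$ holds at $p$ by Theorem \ref{theorem: main}, and at every other prime by Theorem \ref{theorem: izquierdo} applied to the finite extensions of $K$. Finally, $C_0^2$ follows from $C_1^1$ by Lemma \ref{lemma: C1 implies C0}, applied at each prime.
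\end{proof}

\begin{thebibliography}{CTM04}

\bibitem[BK86]{BK} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES \textbf{63} (1986), 107--152.

\bibitem[CTM04]{CTM} J.-L. Colliot-Th\'el\`ene and D. Madore, \emph{Surfaces de Del Pezzo sans point rationnel sur un corps de dimension cohomologique un}, J. Inst. Math. Jussieu \textbf{3} (2004), 1--16.

\bibitem[ELW15]{ELW} H. Esnault, M. Levine and O. Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. \textbf{24} (2015), 693--718.

\bibitem[GL00]{GL} T. Geisser and M. Levine, \emph{The $K$-theory of fields in characteristic $p$}, Invent. Math. \textbf{139} (2000), 459--493.

\bibitem[GS06]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Stud. Adv. Math. 101, Cambridge University Press, 2006.

\bibitem[Hau12]{Hau} O. Haution, \emph{Integrality of the Chern character in small codimensions}, Adv. Math. \textbf{231} (2012), 855--878.

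\bibitem[Izh91]{Izh} O. Izhboldin, \emph{On $p$-torsion in $K^M_*$ for fields of characteristic $p$}, in: Algebraic $K$-theory, Adv. Soviet Math. 4, Amer. Math. Soc., 1991, 129--144.

\bibitem[Izq18]{Izq} D. Izquierdo, \emph{On a conjecture of Kato and Kuzumaki concerning Fano hypersurfaces}, Algebra Number Theory \textbf{12} (2018), 429--454.

\bibitem[KK86]{KK} K. Kato and T. Kuzumaki, \emph{The dimension of fields and algebraic $K$-theory}, J. Number Theory \textbf{24} (1986), 229--244.

\bibitem[Lan52]{Lang} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. (2) \textbf{55} (1952), 373--390.

\bibitem[Mer91]{Mer} A. Merkurjev, \emph{Simple algebras and quadratic forms}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{55} (1991), 218--224.

\bibitem[Qui73]{Qui} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973, 85--147.

\bibitem[Sou85]{Sou} C. Soul\'e, \emph{Op\'erations en $K$-th\'eorie alg\'ebrique}, Canad. J. Math. \textbf{37} (1985), 488--550.

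\bibitem[TT90]{TT} R. W. Thomason and T. Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, in: The Grothendieck Festschrift III, Progr. Math. 88, Birkh\"auser, 1990, 247--435.

\bibitem[Wei13]{Wei} C. Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\bibitem[Wit15]{Wit} O. Wittenberg, \emph{Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano}, Duke Math. J. \textbf{164} (2015), 2185--2211.

\end{thebibliography}

\end{document}
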